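\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{\sc Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\def\C{{\bf C}}
\def\P{{\bf P}}
\def\Z{{\bf Z}}
\def\L{{\cal L}}
\def\A{{\cal A}}
\def\IC{I\!C}
\def\IH{I\!H}
\def\pH{{}^p\!H}
\def\bar{\overline}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Weights and the topology of hypersurface sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe every term of the weight filtration of a complex projective variety through the topology of a flag of hypersurface sections. The description uses intersection complexes of generic unipotent local systems. It follows that the whole weight filtration is preserved by homeomorphisms which respect such flags, and for Whitney flags even by stratified homotopy equivalences. We also prove that the embedded topological type of a family of hypersurfaces determines the weights on the cohomology, the intersection cohomology and the links of the varieties which they cut out.

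\vskip 6pt
\noindent{\sc Key words}: Weight filtration, topological invariance, intersection homology, nearby cycles, Jantzen filtration.
\end{abstract}

\section{Introduction}

Deligne \cite{De1} obtains the weight filtration of a complex algebraic variety from resolutions of singularities. It is an old problem to read it from the topology of the variety itself. For a complete divisor with normal crossings McCrory \cite{MC} identified it with the Zeeman filtration, and Guill\'en \cite{Gu} proved that one inclusion survives in general. Weber \cite{We} found an exact formula for one term: for $X$ complete and equidimensional,
$$W_{k-1}H^k(X)=\ker\big(H^k(X)\to\IH^k(X)\big)\,,$$
see also \cite{HS}. For parameterized spaces Hepler \cite{He} identified the next graded piece of the constant sheaf. No formula involving the space $X$ alone can give all the terms, because of the three-dimensional examples of Steenbrink and Stevens \cite{SS}.

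We show that all the terms become topological once suitable hypersurface sections of $X$ are marked, and we give a formula for them. The singularities are arbitrary. We use complex coefficients. Since $W$ is defined over the rationals, the invariance statements hold over every field of characteristic zero.

\begin{defn}
A smooth, connected, locally closed subvariety $S\subset X$ is {\it principal} if $\bar S\setminus S$ is, Zariski locally on $\bar S$, the zero set of one regular function. A {\it principal stratification} of a locally closed subvariety $Z\subset X$ is a chain
$$Z=Z_n\supset\dots\supset Z_0\supset Z_{-1}=\emptyset$$
of closed subvarieties of $Z$ such that each connected component of $Z_d\setminus Z_{d-1}$, called a {\it stratum}, has dimension $d$ and is principal in $X$.
\end{defn}

Every projective variety $X$ has a principal stratification. To obtain $X_{d-1}$, cut $X_d$ with a hypersurface which contains its singular locus and its components of dimension less than $d$, but no component of dimension $d$. If the hypersurfaces also contain the loci where Whitney's conditions fail, the result is a Whitney stratification.

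Let $j:S\to X$ be the inclusion of a principal subvariety of dimension $n$. The complexes $F=Rj_*\C_S[n]$ and $F_!=j_!\C_S[n]$ are perverse sheaves. They underlie mixed Hodge modules \cite{Sa1}, so they have weight filtrations. Let $B$ be the trace on $X$ of a small open ball centred at a point of $\bar S$. For $\xi\in H^1(B\cap S)$ let $\L_\xi$ be the rank one local system of $\C[[s]]$-modules with monodromy $\gamma\mapsto\exp(s\langle\xi,\gamma\rangle)$, and put
$$\L_{\xi,m}=\L_\xi/s^{m+1}\L_\xi\,.$$
The constant sheaf is a quotient of $\L_{\xi,m}$, and multiplication by $s^m$ makes it also a subsheaf.

\begin{thm}\label{th1}
There is a nonempty Zariski open set $\Omega\subset H^1(B\cap S)$ such that for $\xi\in\Omega$ and $m\geq0$ the following holds over $B$.
\begin{description}
\item[\sc (a)] $W_{n+m}F=F\cap\IC(\L_{\xi,m})$ inside $Rj_*\L_{\xi,m}[n]$.
\item[\sc (a')] $W_{n-m-1}F_!$ is the image in $F_!$ of $\ker\big(j_!\L_{\xi,m}[n]\to\IC(\L_{\xi,m})\big)$.
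\end{description}
\end{thm}

\begin{thm}\label{th2}
Let $X$ be complete and let $Z\subset X$ have a principal stratification. Then
\begin{description}
\item[\sc (b)] $W_{k+w}H^k_c(Z)=\im\big(H^k(X;C^\bullet_{\leq w})\to H^k(X;C^\bullet)\big)$ for all $k$ and $w$.
\end{description}
\end{thm}

The notation is as follows.
\begin{description}
\item[\rm (a)] The intersection complex $\IC(\L_{\xi,m})$ is the image of $j_!\L_{\xi,m}[n]$ in $Rj_*\L_{\xi,m}[n]$, taken in the category of perverse sheaves.
\item[\rm (b)] $C^d$ is the sum of the perverse sheaves $F_!$ over the strata of dimension $d$. The connecting morphisms of the stratification make $C^\bullet$ a complex, with hypercohomology $H^*_c(Z)$. The subcomplex $C^\bullet_{\leq w}$ has terms $W_{d+w}C^d$, which are given by {\sc (a')}.
\end{description}
The right hand sides mention neither equations nor resolutions. This leads to the main result.

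\begin{thm}[Invariance of all weights]\label{th3}
Let $X$ and $X'$ be complete, and let $Z\subset X$ and $Z'\subset X'$ have principal stratifications.
\begin{description}
\item[\sc (c)] If $h:X\to X'$ is a homeomorphism with $h(Z_d)=Z'_d$ for all $d$, then
$$h^*W_lH_c^k(Z')=W_lH_c^k(Z)\qquad\hbox{for all }k,l\,.$$
\item[\sc (d)] Suppose that the strata of $Z$ and $Z'$ are among the strata of Whitney stratifications of $X$ and $X'$. Then the same equality holds for every stratified homotopy equivalence $h:X\to X'$ with $h^{-1}(Z')=Z$.
\end{description}
\end{thm}

Here a map is {\it stratified} if it sends strata into strata of the same dimension. The homotopy inverse and the homotopies are required to be stratified too. Nothing is assumed about orientations. Taking $Z=X$, or $Z$ equal to a single stratum, we get:

\begin{cor}
The weight filtration of a projective variety with a principal Whitney stratification depends only on its stratified homotopy type.
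\end{cor}

\begin{cor}\label{aff}
Let $U\subset\C^N$ be a smooth affine variety and let $\bar U\subset\P^N$ be its closure. The weight filtrations of $H_c^*(U)$ and of the dual $H^*(U)$ depend only on the homeomorphism type of the pair $(\bar U,U)$.
\end{cor}

In particular this pair determines the virtual Betti numbers of $U$ and the rational homology of its dual boundary complex (see \cite{Pa}). In a smooth ambient variety no stratification is needed, and more groups are covered.

\begin{thm}\label{th4}
Let $D_1,\dots,D_r$ and $D'_1,\dots,D'_r$ be hypersurfaces in smooth complete connected varieties $M$ and $M'$. Let $h:M\to M'$ be a homeomorphism with $h(D_i)=D'_i$. Let $Y$, $Y_1$, $Y_2$ be obtained from $\emptyset$, $M$ and the $D_i$ by unions and intersections, and put $Z=Y_1\setminus Y_2$.
\begin{description}
\item[\sc (e)] The map $h$ preserves the weight filtrations of $H^*(Z)$, of $H^*_c(Z)$ and of $\varinjlim H^*(V\cap Z)$, where $V$ runs over the neighbourhoods of $Y$. If $Z$ is equidimensional, the same holds for intersection cohomology.
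\end{description}
\end{thm}

When $Y=Y_2$ is a point, the last group is the cohomology of the link of that point in $Y_1$. For $r=1$ the theorem says that all the weights of a hypersurface and of its complement are invariants of the embedded topological type.

The proofs rest on the relation between weights and monodromy. Let $f$ be a regular function on $X$, and let $j:U\to X$ and $i:D\to X$ be the inclusions of $\{f\neq0\}$ and $\{f=0\}$. Let $\xi_f$ be the class of $\frac1{2\pi\sqrt{-1}}\,d\log f$. For a perverse sheaf $Q$ on $U$ and any class $\xi$, possibly defined only locally, we put
$$\Psi_\xi(Q)=i_*i^*Rj_*(Q\otimes\L_\xi)\,.$$
For $\xi=\xi_f$ this is Beilinson's form \cite{Be2} of the unipotent nearby cycles, and $s$ acts as a nonzero multiple of the logarithm of the monodromy.

\begin{thm}[Gabber, Saito; \cite{BB}, \S5, \cite{Sa1}, \S2, \cite{Sa2}]\label{GS}
If $Q$ is a mixed Hodge module, then $\Psi=\Psi_{\xi_f}(Q)$ underlies a mixed Hodge module, namely $\psi_{f,1}Q(-1)$. It is exact in $Q$ and commutes with proper direct images. We have $W_{k+1}\Psi=M_k$, where $M_\bullet$ is the monodromy filtration of $s$ relative to $\Psi_{\xi_f}(W_\bullet Q)$. As mixed Hodge modules, the kernel and cokernel of $s:\Psi(1)\to\Psi$ are those of $j_!Q\to j_*Q$.
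\end{thm}

The right hand side of {\sc (a)} is a Jantzen filtration in the sense of Beilinson and Bernstein \cite{BB}. The equality {\sc (a)} for $\xi=\xi_f$ is Gabber's theorem; see \cite{LY} for a recent description of this filtration by $b$-functions. That case would suffice for homeomorphisms preserving the local classes $\xi_f$. A general homeomorphism does not preserve them, nor even the span of all logarithmic classes (Example \ref{cubic}). Moreover Jantzen filtrations do depend on the direction $\xi$, see Example \ref{lines} and \cite{Wi}. The new point is that a generic {\it topological} class gives the weight filtration.

We borrow the double complex of Steenbrink \cite{St}, and the complex $C^\bullet$ goes back to Beilinson \cite{Be1}. Flags of hyperplane sections were used by de Cataldo and Migliorini \cite{dCM} to describe a different filtration, the perverse one.

\section{Perverse sheaves}\label{facts}

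On an open set in the classical topology, perverse sheaves are understood to be analytically constructible. The direct images $j_!$ and $Rj_*$ from the complement of the zero set of a function are exact on them. We use three more standard facts.

\begin{description}
\item[\rm (i)] Morphisms of mixed Hodge modules are strict for $W$. The functors $g_!$ preserve complexes of weights $\leq w$, and the functors $g_*$ preserve complexes of weights $\geq w$ (\cite{Sa1}, \S4.5).

\item[\rm (ii)] For a Whitney stratification with finitely many connected strata there is an exact, faithful, $\C$-linear functor $\omega$ from the constructible perverse sheaves to finite-dimensional vector spaces. One takes the sum of the normal Morse groups of the strata (\cite{GM}; \cite{KS}, \S10.3). Exactness of sequences and equality of subobjects can be tested after applying $\omega$.

\item[\rm (iii)] A bounded complex $P^\bullet$ of perverse sheaves is the same as an object $K$ of the filtered derived category for which all $\Gr^dK[d]$ are perverse (\cite{BBD}, 3.1.8). Forgetting the filtration gives the realization of $P^\bullet$, whose hypercohomology is $H^*(X;P^\bullet)$. The pullback by a continuous map $h$ is exact on sheaves. Hence it commutes with realization, naturally in $P^\bullet$, as long as the $h^*P^d$ are perverse.
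\end{description}

A homeomorphism need not preserve analytic constructibility. The following lemma, proved in the Appendix, takes care of this.

\begin{lem}\label{bi}
Let $h$ be a homeomorphism between open subsets of complex varieties. Let $u:P\to Q$ be a morphism of perverse sheaves such that $h^*P$ and $h^*Q$ are perverse. Then $h^*\ker u$ and $h^*\coker u$ are perverse, and they are the kernel and the cokernel of $h^*u$.
\end{lem}

The same then holds for images, preimages, sums and intersections.

\section{Proof of \sc(a)}

We replace $X$ by a Zariski open subset of $\bar S$ on which $D=X\setminus S$ is the zero set of a function $f$. All sheaves are considered over $B$. Write $J_m(\xi)$ for the right hand side of {\sc (a)}, and put $\Psi_\xi=\Psi_\xi(\C_S[n])$ and $\IC=J_0(\xi)$. The {\it monodromy filtration} of a nilpotent operator $s$ is the unique finite filtration $G$ with $sG_k\subset G_{k-2}$ and $s^k:\Gr_k\simeq\Gr_{-k}$ for $k\geq0$.

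\begin{lem}\label{jan}
Suppose that $\Psi_\xi$ is perverse and that $s$ is nilpotent on it, with monodromy filtration $G$. Then $F/\IC=\Psi_\xi/s\Psi_\xi$, and $J_m(\xi)/\IC$ is the image of $G_{m-1}$. The dimension of $\omega(J_m(\xi)/\IC)$ is determined by the dimensions of the spaces $\omega\Gr^G_k\Psi_\xi$.
\end{lem}

\begin{proof}
The cone of $j_!\L_{\xi,m}[n]\to Rj_*\L_{\xi,m}[n]$ is the cone of $s^{m+1}$ acting on $\Psi_\xi$. So the cokernel of this map is $\Psi_\xi/s^{m+1}\Psi_\xi$. Consequently $J_m(\xi)/\IC$ is the kernel of
$$s^m:\Psi_\xi/s\Psi_\xi\longrightarrow\Psi_\xi/s^{m+1}\Psi_\xi\,,$$
which is the image of $\ker s^m$. Apply $\omega$ and take a Jordan basis. Modulo $\im s$, both $\ker s^m$ and $G_{m-1}$ are spanned by the generators of the blocks of size at most $m$. The sizes of the blocks are determined by the dimensions of the graded pieces of $G$.
\end{proof}

For $\xi=\xi_f$ Theorem \ref{GS} gives $G_k=W_{n+1+k}\Psi_{\xi_f}$. By the lemma and strictness,
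\begin{equation}\label{gab}
J_m(\xi_f)=W_{n+m}F\,.
\end{equation}
We now move $\xi$ away from $\xi_f$. The complex $\Psi_\xi$ then has no Hodge theoretic meaning, and we control it on a resolution.

Let $\pi:\widetilde X\to X$ be a projective resolution which is an isomorphism over $S$ and for which $E=\pi^{-1}D$ has simple normal crossings. Let $\tilde j:S\to\widetilde X$ be the inclusion, and let $\widetilde\Psi_\xi$ be the analogue of $\Psi_\xi$ on $\pi^{-1}B$. By proper base change, $R\pi_*\widetilde\Psi_\xi=\Psi_\xi$. Fix a Whitney stratification of $X$ adapted to $S$ and to the complexes $R\pi_*\C_{E_I}$, where the $E_I$ are the intersections of components of $E$. We use $\omega$ for its trace on $B$.

Let $\Omega_0\subset H^1(B\cap S)$ consist of the classes which are nonzero on the meridian of every irreducible component of $E\cap\pi^{-1}B$. This set is Zariski open and contains $\xi_f$. We represent the classes $\xi$ by closed smooth forms, linearly in $\xi$.

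Let $A$ be the direct image under $\tilde j$ of the complex of smooth complex valued forms. It represents $R\tilde j_*\C$, and ${\cal H}^rA=\bigoplus_{|I|=r}\C_{E_I}$. Write $\tau_r=\tau_{\leq r}A$. The complex $A[[s]]$ with differential $d-s\,\xi\wedge$ represents $R\tilde j_*\L_\xi$. Since $\xi\wedge\tau_q\subset\tau_{q+1}$, it has the $s$-stable subcomplex $A'=\prod_{q\geq0}\tau_q\,s^q$. We put
$$\Sigma_\xi=(A[[s]]/A')[n]=\bigoplus_{q\geq0}(A/\tau_q)\,s^q\,[n]\,.$$
The sum is finite. Let $G_k\Sigma_\xi$ be the image of $\bigoplus_q\tau_{k+2q+1}\,s^q[n]$. The operator $d$ preserves $G$, the operator $s\,\xi\wedge$ lowers it by one, and $s$ lowers it by two.

\begin{lem}\label{ste}
The complex $\Sigma_\xi$ is perverse, and $G$ is the monodromy filtration of $s$. For $\xi\in\Omega_0$ the projection from $A[[s]][n]$ induces an isomorphism $\widetilde\Psi_\xi\simeq\Sigma_\xi$.
\end{lem}

\begin{proof}
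We have
$$\Gr^G_k\Sigma_\xi\;\simeq\bigoplus_{q\geq\max(0,-k)}({\cal H}^rA)[n-r]\,s^q\,,\qquad r=k+2q+1\,.$$
These complexes are perverse, and $s^k$ identifies $\Gr_k$ with $\Gr_{-k}$. This proves the first statement.

The complex $\Sigma_\xi$ is acyclic over $S$. It remains to see that $A'$ is acyclic at the points of $E$. Let $\Delta$ be a small coordinate polydisc centred at such a point. Then $\Lambda=H^*(\Delta\setminus E)$ is an exterior algebra, and $\xi\neq0$ in $\Lambda^1$. The $s$-adic filtration of $\Gamma(\Delta;A')$ is complete. The first page of its spectral sequence consists of the spaces $\Lambda^rs^q$ with $r\leq q$, with differential $-s\,\xi\wedge$. For each value of $q-r\geq0$ these spaces form the whole Koszul complex of $\xi$, which is exact. Hence $\Gamma(\Delta;A')$ is acyclic.
\end{proof}

For $\xi\in\Omega_0$ we obtain a spectral sequence of perverse sheaves
$$E_1^{k,b}=\pH^b(R\pi_*\Gr_k^G\Sigma_\xi)\;\Longrightarrow\;\pH^b(\Psi_\xi)\,,\qquad d_r:E_r^{k,b}\to E_r^{k-r,b+1}\,.$$

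\begin{lem}\label{open}
There is a Zariski open set $\Omega\subset\Omega_0$ containing $\xi_f$ with the following properties. For $\xi\in\Omega$ the complex $\Psi_\xi$ is perverse, and the images of the $\pH^0R\pi_*G_k\Sigma_\xi$ form the monodromy filtration of $s$ on it. The dimensions of $\omega\Gr^G_k\Psi_\xi$ are constant on $\Omega$.
\end{lem}

\begin{proof}
The term $s\,\xi\wedge$ of the differential lowers $G$. Therefore the complexes $\Gr_k^G\Sigma_\xi$, the objects $E_1^{k,b}$ and the action of $s$ on them do not depend on $\xi$. The connecting morphism $\Gr_k\to\Gr_{k-1}[1]$ is the sum of the one defined by $d$ and of the chain map $-s\,\xi\wedge$. So $d_1$ is an affine function of $\xi$. Consider the conditions
\begin{equation}\label{cond}
E_2^{k,b}=0\ \hbox{ for }b\neq0\,,\qquad s^k:E_2^{k,0}\simeq E_2^{-k,0}\ \hbox{ for }k\geq0\,.
\end{equation}
After applying $\omega$, the first page is a family of complexes of finite-dimensional vector spaces, one for each value of $k+b$. The first condition says that each of them is exact except at one place. This is Zariski open, and where it holds the ranks of all the maps $d_1$ are constant. There the spaces $\omega E_2^{k,0}$ form vector bundles, so the second condition is Zariski open as well. Let $\Omega\subset\Omega_0$ be the set where both hold.

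For $\xi\in\Omega$ the second page is concentrated in degree $b=0$, so the spectral sequence degenerates. Thus $\Psi_\xi$ is perverse, with graded pieces $E_2^{k,0}$. By (\ref{cond}) the induced filtration is the monodromy filtration.

It remains to check that $\xi_f\in\Omega$. By Lemma \ref{ste} and Theorem \ref{GS} for $f\circ\pi$, the filtration $G$ of $\Sigma_{\xi_f}$ is the weight filtration of a mixed Hodge module, shifted by $n+1$. Our first page is that of the weight spectral sequence of its direct image. The term $E_1^{k,b}$ is pure of weight $n+1+k+b$, so this spectral sequence degenerates at $E_2$ and induces the weight filtration on the abutment. By Theorem \ref{GS} for $f$, the abutment is concentrated in degree $0$, and its weight filtration is the shifted monodromy filtration. This gives (\ref{cond}).
\end{proof}

\begin{lem}\label{incl}
For $\xi\in\Omega$ we have $J_m(\xi)\subset W_{n+m}F$.
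\end{lem}

\begin{proof}
The perverse sheaf $T=(A/\tau_0)[n]$ underlies the mixed Hodge module $R\tilde j_*\C[n]/\C_{\widetilde X}[n]$. As $E$ has normal crossings, $W_{n+r}T=(\tau_r/\tau_0)[n]$.

The kernel of the morphism $F\to\pH^0R\pi_*T$ is a quotient of the pure module $\pH^0R\pi_*\C_{\widetilde X}[n]$. So it lies in $W_nF=\IC$. It contains $\IC$, because the target is supported on $D$. We get a monomorphism of mixed Hodge modules
$$\gamma:F/\IC\longrightarrow\pH^0R\pi_*T\,.$$

Reduction modulo $s$ is a map of complexes $\rho:\Sigma_\xi\to T$, and it sends $G_{m-1}\Sigma_\xi$ into $W_{n+m}T$. Under the isomorphism of Lemma \ref{ste} it is the restriction to $E$ of the composition $A[[s]][n]\to A[n]\to T$. Hence $\pH^0R\pi_*\rho$ is the projection $\Psi_\xi\to F/\IC$ followed by $\gamma$.

By Lemmas \ref{jan} and \ref{open}, $\gamma(J_m(\xi)/\IC)$ therefore lies in the image of $\pH^0R\pi_*W_{n+m}T$. That image has weights $\leq n+m$. The lemma follows since $\gamma$ is injective and strict.
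\end{proof}

By Lemmas \ref{jan} and \ref{open} the dimension of $\omega J_m(\xi)$ is constant on $\Omega$. By (\ref{gab}) it equals the dimension of $\omega W_{n+m}F$. So the inclusion of Lemma \ref{incl} is an equality, which is {\sc (a)}.

Verdier duality turns $F/W_{n+m}F$ into $W_{n-m-1}F_!$, and it turns the inclusion $\C\to\L_{\xi,m}$ into the projection $\L_{-\xi,m}\to\C$. Replacing $\Omega$ by $\Omega\cap(-\Omega)$ we obtain {\sc (a')}. \qed

\begin{exmp}\label{lines}
It is not enough that $\xi$ has nonzero residues along $D$. Let $D\subset\C^2$ consist of three lines through the origin, and let $\xi$ have residues $1,1,-2$. Then $S\simeq\C^*\times R$ with $R=\P^1\setminus\{0,1,\infty\}$, and $\L_{\xi,m}$ comes from $R$. The map $H^2(S)\to H^2(S;\L_{\xi,m})$ is the map $H^1(R)\to H^1(R;\L_{\xi,m})$, which has rank at least one. The stalk of $\IC(\L_{\xi,m})$ at the origin vanishes in the corresponding degree. So $J_m(\xi)\neq F$ for every $m$, whereas $W_4F=F$.
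\end{exmp}

\section{Proof of \sc(b)}

For a bounded complex $P^\bullet$ of mixed Hodge modules let $P^\bullet_{\leq w}$ be the subcomplex with terms $W_{d+w}P^d$.

\begin{lem}\label{glob}
If $X$ is complete, then $W_{k+w}H^k(X;P^\bullet)$ is the image of $H^k(X;P^\bullet_{\leq w})$.
\end{lem}

\begin{proof}
The subcomplex has weights $\leq w$, and the quotient complex has weights $>w$. By \S\ref{facts}(i) their $k$-th hypercohomology groups have weights $\leq k+w$ and $>k+w$ respectively. The claim follows from the long exact sequence.
\end{proof}

It remains to identify $C^\bullet$ with the extension by zero $\C_Z$ in the derived category of mixed Hodge modules. Put $K_d=\C_{Z\setminus Z_{d-1}}$. There are distinguished triangles
$$K_{d+1}\longrightarrow K_d\longrightarrow C^d[-d]\stackrel{\delta}\longrightarrow K_{d+1}[1]\,.$$
Assume by descending induction that $K_{d+1}\simeq C^{\geq d+1}$. The complex $C^{\geq d+1}[1]$ starts in degree $d$, so $\delta$ is an actual morphism $C^d\to\ker(C^{d+1}\to C^{d+2})$. Hence $K_d\simeq C^{\geq d}$, and finally $\C_Z\simeq C^\bullet$.

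The underlying complex of perverse sheaves is the one attached by \S\ref{facts}(iii) to the filtration of $\C_Z$ by the subsheaves $K_d$. Two identifications of its realization with $\C_Z$ differ by a locally constant function on $Z$, and multiplication by such a function preserves $W$. Now Lemma \ref{glob} gives {\sc (b)}. \qed

\begin{rem}
The quotient $C^\bullet/C^\bullet_{\leq-1}$ is the sum of the shifted intersection complexes of the closures of the strata. So for $Z=X$ and $w=-1$ the formula says that $W_{k-1}H^k(X)$ is the kernel of $H^k(X)\to\bigoplus_S\IH^k(\bar S)$. This is the term treated in \cite{We}, where it is shown that the irreducible components of $X$ suffice.
\end{rem}

\section{Proof of \sc(c)}\label{homeo}

Let $S$ be a stratum of $Z$ and let $S'=h(S)$. Denote the sheaves attached to $S'$ by $F'$ and $F'_!$. For $x\in\bar S$ take small balls $B'$ around $h(x)$ and $B$ around $x$ with $h(B)\subset B'$. The map
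$$h^*:H^1(B'\cap S')\longrightarrow H^1(B\cap S)$$
is a linear isomorphism, since both groups compute the limit over all neighbourhoods. Two nonempty Zariski open subsets of a vector space meet. So there is a class $\xi'\in\Omega'$ with $\xi=h^*\xi'\in\Omega$.

Over $B$ the functor $h^*$ takes $j'_!\L_{\xi',m}[n]$ and $Rj'_*\L_{\xi',m}[n]$ to the corresponding perverse sheaves for $\xi$. By Lemma \ref{bi} and {\sc (a')}, the complex $h^*W_lF'_!$ is perverse over $B$ and is mapped isomorphically onto $W_lF_!$. Both properties are local, so they hold on $X$.

We also have $h^*K'_d=K_d$. Therefore $h^*$ identifies the complexes $C'^\bullet$ and $C^\bullet$ together with their subcomplexes $C'^\bullet_{\leq w}$ and $C^\bullet_{\leq w}$. The conclusion follows from \S\ref{facts}(iii) and {\sc (b)}. \qed

\begin{exmp}\label{cubic}
Let $X$ be the cone over a smooth plane cubic $C$, and let $f$ be a nonzero linear form. Choose a continuous map $u:C\to S^1$ which is not null-homotopic. The homeomorphism $h(v)=u([v])\,v$ preserves $\{f=0\}$, and
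$$h^*\xi_f=\xi_f+[u]\,.$$
The class $[u]$ is real, nonzero and of weight one. So $h^*\xi_f$ is not a combination of logarithmic differentials of meromorphic functions, and Theorem \ref{GS} does not apply to it.
\end{exmp}

\begin{exmp}
The closure cannot be omitted in Corollary \ref{aff}. The surfaces $(\P^1\setminus\{0,1,\infty\})\times\C$ and $(C\setminus\{pt\})\times\C$ are both homeomorphic to an open orientable four-dimensional handlebody of genus two. Their first cohomology groups have weights $2$ and $1$ respectively.
\end{exmp}

\section{Proof of \sc(d)}

A stratified homotopy equivalence $h$ induces a bijection $S\mapsto S'$ of the strata, with $h^{-1}(S')=S$. Call $h$ {\it good at $x$} if $B\cap S\to B'\cap S'$ is a homotopy equivalence for every stratum $S$. Here $B'$ and $B$ are small balls around $h(x)$ and $x$ with $h(B)\subset B'$.

\begin{lem}\label{good}
A stratified homotopy equivalence is good at every point.
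\end{lem}

\begin{proof}
Let $k_t:X\to X$ be a stratified homotopy starting at the identity. The path $k_t(x)$ stays in one stratum. Fix $t_0$ and a small ball $B_0$ around $k_{t_0}(x)$. Choose $B$ around $x$ with $k_t(B)\subset B_0$ for $t$ near $t_0$.

By local triviality along the stratum, for such $t$ and a small ball $B_t$ around $k_t(x)$ the inclusion $B_t\cap S\subset B_0\cap S$ is a homotopy equivalence. So $k_t$ is good at $x$ exactly when the maps $k_t:B\cap S\to B_0\cap S$ are homotopy equivalences. This condition is locally constant in $t$, hence it holds for all $t$.

If $g$ is a homotopy inverse of $h$, it follows that $gh$ and $hg$ are good everywhere. Consider the three consecutive local maps at $x$, $h(x)$ and $gh(x)$. Both compositions of two adjacent ones are homotopy equivalences, so all three are.
\end{proof}

Let $\cal V$ be a local system on the part of a stratum $S'$ lying in an open set $O$. Over $h^{-1}O$ we have $h^*j'_!{\cal V}=j_!h^*{\cal V}$, and the lemma gives $h^*Rj'_*{\cal V}\simeq Rj_*h^*{\cal V}$.

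Consider complexes constructible for the given stratification. Those in ${}^pD^{\leq0}$ are the iterated extensions of complexes $j'_!{\cal V}[a]$ with $a\geq\dim S'$. Those in ${}^pD^{\geq0}$ are the iterated extensions of complexes $Rj'_*{\cal V}[a]$ with $a\leq\dim S'$. Hence $h^*$ is an exact functor on the perverse sheaves constructible for the stratification.

The lemma also shows that $H^1(B'\cap S')\to H^1(B\cap S)$ is an isomorphism. The argument of \S\ref{homeo} now applies, with this exactness in place of Lemma \ref{bi}. It gives
$$h^*W_lH^k(X';\C_{Z'})\subset W_lH^k(X;\C_Z)\,.$$
The homotopy inverse induces the inverse map on these groups and satisfies the same inclusion. So equality holds. \qed

\section{Proof of \sc(e)}

Let $\A$ be the following category. An object consists of mixed Hodge modules $P$ on $M$ and $P'$ on $M'$, with an isomorphism $h^*P'\simeq P$ of the underlying complexes which carries each $h^*W_lP'$ isomorphically onto $W_lP$. A morphism is a compatible pair of morphisms of mixed Hodge modules. We denote an object simply by $P$.

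The category $\A$ contains the shifted constant sheaf. By strictness and Lemma \ref{bi} it is closed under kernels, cokernels and the functors $W_l$. It is also closed under Verdier duality.

\begin{prop}\label{stab}
Let $D$ be a union of some of the $D_i$, and let $j:M\setminus D\to M$ be the inclusion. Then $j_*j^*$ and $j_!j^*$ preserve $\A$.
\end{prop}

\begin{proof}
By duality it suffices to treat $j_*j^*$. Fix $l$ and put $Q=W_lj^*P$. By \S\ref{facts}(i),
$$j_{!*}Q\;\subset\;W_lj_*j^*P=W_lj_*Q\;\subset\;j_*Q\,.$$
We shall describe the middle term in a small ball $B$ around a point of $D$. Let $f_1,\dots,f_e$ be equations of the local branches of $D$. After passing to an \'etale neighbourhood we may take them algebraic. The classes $\xi_{f_\nu}$ form a basis of $H^1(B\setminus D)=\C^e$.

For $\xi\in\C^e$ and an integer $m$ put
$$\Phi_\xi(Q)=\coker\big(j_!(Q\otimes\L_{\xi,m})\to Rj_*(Q\otimes\L_{\xi,m})\big)\,.$$
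This perverse sheaf carries the operator $s$ and the filtration $L_k=\im\Phi_\xi(W_kQ)$. Reduction modulo $s$ gives a surjection $\rho:\Phi_\xi(Q)\to j_*Q/j_{!*}Q$.

Define subobjects $M_a^k\subset L_k$ by induction on $k$ and, for fixed $k$, by descending induction on $i$:
\begin{align*}
M^k_{k-i}&=M^{k-1}_{k-i}+s^iM^k_{k+i}&&(i>0)\,,\\
M^k_{k+i}&=\ker\big(s^{i+1}:L_k\to L_k/M^k_{k-i-2}\big)&&(i\geq0)\,.
\end{align*}
The second induction starts because $s^{m+1}=0$. These are Deligne's formulas (\cite{De2}, 1.6.13): if the monodromy filtration of $s$ relative to $L$ exists, then it is $M^l_\bullet$. Let $T(\xi)\subset j_*Q$ be the preimage of $\rho(M^l_{l-1})$. We claim that for $m$ large and $\xi$ generic
\begin{equation}\label{T}
T(\xi)=W_lj_*Q\,.
\end{equation}

First let $\xi=(a_1,\dots,a_e)$ have positive integer coordinates. Then $\xi=\xi_f$ for $f=\prod f_\nu^{a_\nu}$. As in Lemma \ref{jan}, $\Phi_\xi(Q)=\Psi_\xi(Q)/s^{m+1}\Psi_\xi(Q)$. The operator $s$ lowers the weights of $\Psi_\xi(Q)$ by two, so the lowest weight occurs in its kernel and the highest in its cokernel. By Theorem \ref{GS} this kernel and cokernel do not depend on the $a_\nu$. Hence one integer $m$, which we now fix, satisfies $s^{m+1}\Psi_\xi(Q)=0$ for all these $\xi$. Then $\Phi_\xi(Q)=\Psi_\xi(Q)$, and Theorem \ref{GS} gives $M^l_{l-1}=W_l\Psi_\xi(Q)$. Strictness of $\rho$ proves (\ref{T}) in this case.

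Next, the set of all $\xi$ satisfying (\ref{T}) is constructible. Let
$$R=\C[s_1,\dots,s_e]/(s_1,\dots,s_e)^{m+1}\,.$$
Define $\Phi_R$ like $\Phi_\xi$, using the rank one local system of $R$-modules with monodromy $\exp s_\nu$ around the $\nu$-th branch. Since $j_!$ and $Rj_*$ are exact,
$$\Phi_\xi(W_kQ)=\Phi_R(W_kQ)\otimes_R\C[s]/s^{m+1}\,,\qquad s_\nu\mapsto a_\nu s\,.$$
Thus $\omega T(\xi)$ is obtained from fixed vector spaces by finitely many kernels and cokernels of linear maps depending polynomially on $\xi$. Its equality with a fixed subspace is a constructible condition.

A constructible subset of $\C^e$ containing $\Z_{>0}^e$ contains a nonempty Zariski open set. This proves the claim.

The same holds on $M'$, and we may use the same $m$. As in \S\ref{homeo}, choose $\xi'$ such that both $\xi'$ and $h^*\xi'$ satisfy (\ref{T}). Since $P$ belongs to $\A$, Lemma \ref{bi} gives $h^*T'(\xi')=T(h^*\xi')$. So $h$ preserves $W_lj_*j^*P$ locally, and hence globally.
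\end{proof}

A bounded complex in $\A$ defines complexes of mixed Hodge modules $K$ and $K'$, and by \S\ref{facts}(iii) an isomorphism $h^*K'\simeq K$ of their realizations. We then call $K$ {\it marked}. By Lemma \ref{glob}, the induced isomorphism $H^*(M';K')\simeq H^*(M;K)$ preserves $W$.

Apply the exact functors of Proposition \ref{stab} term by term, and take the cone of $j_!j^*K\to K$ and the fibre of $K\to j_*j^*K$. We see that if $K$ is marked, then so are $K\otimes\C_D$ and $R\Gamma_DK$. Each of the sets $Y$, $Y_1$, $Y_2$ is an intersection of such unions $D$. By iteration the same holds for these sets, and one more cone gives the two direct images from their complements. These objects are characterized by adjunction, so the isomorphisms obtained are the natural ones induced by $h^*K'\simeq K$.

Let $i_Z:Z\to M$ be the inclusion. Starting from $\C_M$ we find that
$$i_{Z!}\C_Z\,,\qquad Ri_{Z*}\C_Z\,,\qquad (Ri_{Z*}\C_Z)\otimes\C_Y$$
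are marked. Their hypercohomology groups are the three groups in {\sc (e)}.

Finally, let $Z$ have pure dimension $n$. The module $\Gr^W_n\pH^n(\C_{Y_1})$ belongs to $\A$, and its restriction to $M\setminus Y_2$ is the intersection complex of $Z$ (\cite{Sa1}, \S4.5). The resulting isomorphism of intersection complexes is the natural one up to a scalar on each irreducible component, which does not affect $W$. The same operations now give the statement for intersection cohomology. \qed

\begin{rem}
For a singular noncomplete $Z$, Theorem \ref{th3} covers only cohomology with compact supports, or equivalently Borel--Moore homology. We have treated ordinary cohomology and links only in the embedded setting of Theorem \ref{th4}.
\end{rem}

\section{Appendix}

We prove Lemma \ref{bi}. Identify the two spaces by means of $h$. We then have one topological space with two complex structures.

We claim that ${\rm Hom}(K,K')=0$ whenever $K\in{}^pD^{\leq0}$ for one structure and $K'\in{}^pD^{\geq1}$ for the other. The complex $K$ is an iterated extension of complexes ${\cal G}[-a]$, where $\cal G$ is a sheaf supported on an analytic set $A$ of real dimension at most $-2a$. The complex $K'$ is an iterated extension of complexes $Ri_{T*}{\cal V}[-b]$. Here $T$ is a locally closed manifold of complex dimension $t$ for the second structure, $\cal V$ is a local system on $T$, and $b\geq1-t$.

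Poincar\'e--Verdier duality on $T$ holds for arbitrary sheaves. It gives
$${\rm Hom}({\cal G}[-a],Ri_{T*}{\cal V}[-b])=H_c^{2t-a+b}(A\cap T;{\cal G}\otimes{\cal V}^\vee)^*\,.$$
The set $A\cap T$ is locally closed both in $A$ and in $T$, so its cohomological dimension is at most $\min(2t,-2a)$. Since
$$2t-a+b\;\geq\;t-a+1\;>\;\min(2t,-2a)\,,$$
the group vanishes. This proves the claim.

The cone $K$ of $u$ is constructible for both structures. It therefore has two truncation triangles
$${}^p\tau_{\leq-1}K\longrightarrow K\longrightarrow{}^p\tau_{\geq0}K\longrightarrow{}\,.$$
By the claim, the identity of $K$ extends to morphisms between these triangles in both directions. The two compositions are identities, by the uniqueness of truncation within each $t$-structure. The outer terms of the triangles are $(\ker u)[1]$ and $\coker u$, computed in the two structures. Hence they agree. \qed

\begin{thebibliography}{BBD}

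\bibitem[Be1]{Be1} A.~Beilinson, {\it On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987), 27--41.

\bibitem[Be2]{Be2} A.~Beilinson, {\it How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987), 42--51.

\bibitem[BB]{BB} A.~Beilinson, J.~Bernstein, {\it A proof of Jantzen conjectures}, Adv. Soviet Math. 16, Part 1 (1993), 1--50.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[dCM]{dCM} M.~de Cataldo, L.~Migliorini, {\it The perverse filtration and the Lefschetz hyperplane theorem}, Ann. of Math. 171 (2010), 2089--2113.

\bibitem[De1]{De1} P.~Deligne, {\it Th\'eorie de Hodge II, III}, Publ. Math. IHES 40 (1971), 5--57; 44 (1974), 5--77.

\bibitem[De2]{De2} P.~Deligne, {\it La conjecture de Weil II}, Publ. Math. IHES 52 (1980), 137--252.

\bibitem[GM]{GM} M.~Goresky, R.~MacPherson, {\it Stratified Morse Theory}, Springer, 1988.

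\bibitem[Gu]{Gu} F.~Guill\'en, {\it Une relation entre la filtration par le poids de Deligne et la filtration de Zeeman}, Compositio Math. 61 (1987), 201--227.

\bibitem[HS]{HS} M.~Hanamura, M.~Saito, {\it Weight filtration on the cohomology of algebraic varieties}, arXiv:math/0605603.

\bibitem[He]{He} B.~Hepler, {\it The weight filtration on the constant sheaf on a parameterized space}, arXiv:1811.04328.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, {\it Sheaves on Manifolds}, Springer, 1990.

\bibitem[LY]{LY} A.~L\H{o}rincz, R.~Yang, {\it Filtrations on D-modules and multiplicities of roots of Bernstein--Sato polynomials}, arXiv:2609.05215.

\bibitem[MC]{MC} C.~McCrory, {\it On the topology of Deligne's weight filtration}, Proc. Sympos. Pure Math. 40, Part 2 (1983), 217--226.

\bibitem[Pa]{Pa} S.~Payne, {\it Boundary complexes and weight filtrations}, arXiv:1109.4286.

\bibitem[Sa1]{Sa1} M.~Saito, {\it Mixed Hodge modules}, Publ. RIMS 26 (1990), 221--333.

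\bibitem[Sa2]{Sa2} M.~Saito, {\it Extension of mixed Hodge modules}, Compositio Math. 74 (1990), 209--234.

\bibitem[St]{St} J.~Steenbrink, {\it Limits of Hodge structures}, Invent. Math. 31 (1976), 229--257.

\bibitem[SS]{SS} J.~Steenbrink, J.~Stevens, {\it Topological invariance of the weight filtration}, Indag. Math. 46 (1984), 63--76.

\bibitem[We]{We} A.~Weber, {\it Pure homology of algebraic varieties}, Topology 43 (2004), 635--644.

\bibitem[Wi]{Wi} G.~Williamson, {\it Local Hodge theory of Soergel bimodules}, arXiv:1410.2028.

\end{thebibliography}

\end{document}
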